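# Limit Laws for the Densest Subgraph of a Sparse Random Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximum subgraph density of an Erdős–Rényi graph with average degree $c$ converges to a constant $\varrho(c)$, as conjectured by Hajek and proved by Anantharam and Salez. For every $c\ge 50$ we find its limiting distribution, jointly with that of the size of the densest subgraph. If $\varrho(c)$ is irrational, the density is asymptotically normal and the relative size converges to a constant. If $\varrho(c)$ is rational, the density has a two-piece normal limit, and the relative size approaches one of two values, each with probability one half. The central limit theorem therefore fails on a dense set of degrees in this range.

**MSC Codes:** 05C80, 60F05, 90C35

**Keywords:** densest subgraph, load balancing, random graphs, non-Gaussian limits

## 1 Introduction

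The maximum subgraph density of a graph $G$ is
$$\rho(G)=\max_{S\neq\varnothing}\frac{e(S)}{|S|},$$
where $e(S)$ is the number of edges inside the vertex set $S$. A maximizer is called a *densest subgraph*. If each edge is a unit task that can be split between its endpoints, then $\rho(G)$ is the smallest achievable maximum load. Hajek (1990) studied this problem on random graphs of fixed average degree $c$ and conjectured that $\rho$ converges to a constant $\varrho(c)$ described by a recursion on trees. Anantharam and Salez (2016) proved the conjecture.

Their theorem leaves two basic questions. Is $\rho$ asymptotically normal? Does the fraction of vertices in a densest subgraph converge to a constant? To our knowledge, neither has been answered for any $c>1$.

We show that in general the answer to both is no, and we identify the limit laws for all $c\ge50$. In that range, both answers are yes exactly when $\varrho(c)$ is irrational. We do not determine the limit laws for $1<c<50$.

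Arithmetic enters for the following reason. When $\varrho(c)$ is rational, the graph contains linearly many small sets whose deletion removes exactly $\varrho(c)$ edges per vertex. A densest subgraph keeps these sets if $\rho<\varrho(c)$ and drops them if $\rho>\varrho(c)$. A fluctuation of order $n^{-1/2}$ thus moves a positive fraction of the vertices. Since the size of the subgraph is the denominator of the density, upward and downward fluctuations of $\rho$ have different scales.

The proof has three parts.

1. The complement of a densest subgraph breaks into small clusters. This gives an exact equation for $\rho$ in terms of a sum of local weights.
2. This sum is asymptotically normal, and its mean can be computed to within $O(1)$. We need an accurate mean because the outcome depends on which side of $\varrho(c)$ the density falls.
3. The limiting equation has a corner at every rational density in the relevant range, and nowhere else.

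**Related Literature.** The closest work is Anantharam and Salez (2016). Ding and Du (2023) show that $\varrho$ is continuous and strictly increasing and that densest subgraphs have linear size for $c>1$. They use $\varrho$ to locate the detection threshold for correlated random graphs. The degrees at which $\varrho$ crosses an integer are the orientability thresholds of Cain, Sanders and Wormald (2007) and Fernholz and Ramachandran (2007).

Several other global parameters of sparse random graphs are asymptotically normal. These include the size of the $k$-core above its threshold (Janson and Luczak, 2008), the matching number (Glasgow, Kwan, Sah and Sawhney, 2024), and the circumference for $c\ge20$ (Anastos, Erde, Kang and Pfenninger, 2025). The last paper also reduces an optimization problem to small exceptional components. A two-point law for a macroscopic quantity was found in a different setting by Coja-Oghlan, Cooley, Kang, Lee and Ravelomanana (2022).

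Deriving normality from the short range of local changes is the stabilization principle of Penrose and Yukich (2001). Our normal approximation uses the decomposition of Barbour, Karoński and Ruciński (1989). The passage to a fixed number of edges uses the monotonicity argument of Janson (2007).

**Outline.** Section 2 defines the model and the constants in the limit laws. Section 3 states the theorems, and Section 4 concludes. All proofs are in the appendix.

**Notation.** We write $e(G)$ for the number of edges of $G$, and $i(B)$ for the number of edges with at least one endpoint in $B$. A vertex set is *connected* if it induces a connected graph. The symbols $\partial^+$ and $\partial^-$ denote right and left derivatives in $t$. An event holds *whp* if its probability tends to one. Constants may depend on $c$, and logarithms are natural.

## 2 Model and Local Expansion

### 2.1 Model

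Fix $c\ge50$ and put $\tau=c/2+1$. In the *binomial model*, each pair from $\{1,\dots,n\}$ is an edge independently with probability $p=c/n$. In the *uniform model*, the graph is chosen uniformly among those with $\lfloor cn/2\rfloor$ edges. We write $G_n$ for the graph in either model.

### 2.2 Local Weights

For $t\ge0$, deleting a set $B$ from the graph changes the quantity "edges minus $t$ times vertices" by
$$g_t(B)=t|B|-i(B).$$
Define the best deletion inside a set $U$, and its Möbius transform, by
$$f_t(U)=\max_{B\subseteq U}g_t(B),\qquad w_t(U)=\sum_{B\subseteq U}(-1)^{|U\setminus B|}f_t(B). \tag{2.1}$$
These depend only on the graph $T$ induced on $U$ and on the numbers $d_u$, $u\in U$, of neighbors of $u$ outside $U$. We therefore also write $w_t(T,d)$.

Let $D_1,D_2,\dots$ be independent Poisson variables with mean $c$. For $0\le t\le\tau$, set
$$\varphi(t,c)=\frac c2-t+\sum_{j\ge1}\frac{c^{j-1}}{j!}\sum_{T}\mathbf E\big[w_t(T,(D_1,\dots,D_j))\big], \tag{2.2}$$
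where $T$ ranges over the trees on $\{1,\dots,j\}$.

**Example 2.1.** A single vertex of degree $d$ has weight $(t-d)_+$, so the first term of the series is $\mathbf E(t-D_1)_+$. It has a corner at each integer. Larger trees produce corners at the other rationals.

**Proposition 2.1.** *The series (2.2) converges absolutely. The function $\varphi(\cdot,c)$ is convex, with slopes in $[-1,-0.98]$. It has a unique zero, which lies in $[c/2,\tau)$ and equals $\varrho(c)$. For $1\le t<\tau$, it is differentiable at $t$ if and only if $t$ is irrational.*

*Proof.* See SA.4. ∎

The two possible sizes of a densest subgraph will be
$$\underline s=-\partial^+\varphi(\varrho(c),c),\qquad \overline s=-\partial^-\varphi(\varrho(c),c).$$
By the proposition, $0.98\le\underline s\le\overline s\le1$, and $\underline s=\overline s$ exactly when $\varrho(c)$ is irrational.

## 3 Limit Theorems

### 3.1 Main Result

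Let $s(z)=\underline s$ for $z>0$ and $s(z)=\overline s$ for $z\le0$.

**Theorem 3.1.** *Fix $c\ge50$ and either model, and let $S_n$ be any densest subgraph of $G_n$. There is $\sigma>0$, depending on $c$ and the model, such that*
$$\left(\sqrt n\,\big(\rho(G_n)-\varrho(c)\big),\ \frac{|S_n|}{n}\right)\ \stackrel{d}{\longrightarrow}\ \left(\frac{\sigma Z}{s(Z)},\ s(Z)\right),\qquad Z\sim\mathcal N(0,1).$$
*In particular:*

*(a) If $\varrho(c)$ is irrational, then $\rho(G_n)$ is asymptotically normal and $|S_n|/n$ converges in probability to a constant.*

*(b) If $\varrho(c)$ is rational, then the limit of the first coordinate is not normal, and $|S_n|/n$ converges in law to the uniform distribution on two distinct points.*

*Proof.* See SA.5. ∎

**Remark 3.1.** In case (b) the limiting density is discontinuous at zero. By convergence of types, no other centering or scaling gives a nondegenerate normal limit.

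### 3.2 The Exceptional Degrees

The next result shows that both cases occur in every interval of degrees above 50.

**Theorem 3.2.** *The function $\varrho$ is continuous and strictly increasing on $[50,\infty)$. At each $c>50$, its right and left derivatives are $\gamma/\underline s$ and $\gamma/\overline s$, where $\gamma=\partial_c\varphi(\varrho(c),c)>0$. Hence, for $c>50$, the following are equivalent:*

*(i) $\rho(G_n)$ is asymptotically normal;*

*(ii) $\varrho(c)$ is irrational;*

*(iii) $\varrho$ is differentiable at $c$.*

*They fail on a countable dense subset of $(50,\infty)$.*

*Proof.* See SA.5. ∎

### 3.3 Balanced Loads

Split each edge between its endpoints so as to minimize the sum of the squared vertex loads. The resulting *balanced loads* $\lambda_v$ are unique, and for all $t\ge0$ they satisfy
$$\sum_v(\lambda_v-t)_+=\max_S\big(e(S)-t|S|\big), \tag{3.1}$$
where $S$ may be empty (Hajek, 1990; Anantharam and Salez, 2016). The latter paper proves that their empirical distribution converges. The expansion (2.2) determines the nature of the limit.

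**Theorem 3.3.** *For $c\ge50$, the limiting load distribution is purely atomic. It has mass $\overline s$ at its maximum $\varrho(c)$, and the rest of its mass is on rationals. Every rational in $[1,\varrho(c))$ is an atom.*

*Proof.* See SA.5. ∎

## 4 Conclusion

For $c\ge50$, the fluctuations of the densest subgraph are driven by a single Gaussian variable, and the rationality of $\varrho(c)$ decides whether the response to it is linear. The bound on $c$ is needed for the two union bounds in SA.2, and we have not optimized it. To reach all $c>1$, one would have to rule out competing dense subgraphs that cannot be obtained from one another by changes on small sets. We leave this open.

# Supplemental Appendix

We work in the binomial model unless stated otherwise, and put $L=\lceil\log n\rceil$. The central object is
$$H(t)=\max_{|S|\ge0.98n}\big(e(S)-t|S|\big)=e(G)-tn+\max_{|B|\le n/50}g_t(B). \tag{SA.0}$$
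It is convex and strictly decreasing in $t$, and it does not decrease when edges are added.

## SA.1 Combinatorics of the Weights

Call a nonempty set $U$ *$t$-essential* if $g_t(U)>g_t(B)$ for every proper subset $B$ of $U$. A $t$-essential set is also $t'$-essential for all $t'\ge t$. A *cluster* is a connected $\tau$-essential set. A set $U$ is *light* if it is connected and $i(U)\le\tau|U|$. Every cluster is light.

The function $i$ is submodular, so
$$g_t(A\cup B)+g_t(A\cap B)\ge g_t(A)+g_t(B). \tag{SA.1}$$
Also, $g_t$ is additive over disjoint sets with no edges between them.

**Lemma SA.1.1.** *Let $0\le t\le\tau$.*

*(a) If $w_t(U)\ne0$, then $U$ is a cluster.*

*(b) If the union of two clusters is connected, then it is light.*

*(c) If $|U|=j$, then $|w_t(U)|\le\tau j2^j$. The map $t\mapsto w_t(U)$ is piecewise linear with rational breakpoints. Its derivative has absolute value and total variation at most $j2^j$.*

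*Proof.* (a) Clearly $w_t(\varnothing)=0$. Suppose $U$ splits into nonempty sets $U_1,U_2$ with no edges between them. Then $f_t(B)=f_t(B\cap U_1)+f_t(B\cap U_2)$ for $B\subseteq U$, and both terms have zero alternating sum in (2.1).

Suppose next that $U$ is nonempty and not $t$-essential. Then some proper subset $B_0$ maximizes $g_t$ over the subsets of $U$. By (SA.1), $g_t(B\cap B_0)\ge g_t(B)$ for every $B\subseteq U$. Fixing $v\in U\setminus B_0$, we get $f_t(B)=f_t(B\setminus\{v\})$ for all $B\subseteq U$, so the terms of (2.1) cancel in pairs.

(b) For clusters $U,V$, (SA.1) gives
$$g_\tau(U\cup V)\ge g_\tau(U)+g_\tau(V)-g_\tau(U\cap V)\ge g_\tau(U)>0.$$

(c) Each of the $2^j$ functions $f_t(B)$ takes values in $[0,\tau j]$. It is a maximum of finitely many linear functions with integer coefficients and slopes in $[0,j]$. ∎

## SA.2 Two Union Bounds

**Lemma SA.2.1.** *In either model, whp every densest subgraph has at least $0.98n$ vertices. On this event, $\rho(G_n)$ is the unique zero of $H$.*

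*Proof.* Condition on $e(G)=m$. We may assume $m\ge24.9n$. A densest subgraph of size $j=xn$ contains at least $xm$ edges. For a fixed set $S$ of that size, $e(S)$ is hypergeometric with mean at most $x^2m$. The Chernoff–Hoeffding bound gives
$$\mathbf P(e(S)\ge xm)\le\exp\Big\{-m\big[x\log(1/x)-(1-x)\log(1+x)\big]\Big\}.$$
On $(0,1]$ we have $\log(1/x)\ge2(1-x)/(1+x)$ and $(1+x)\log(1+x)\le2x\log2$. The bracket is therefore at least $(1-\log2)\,x\log(1/x)$, and the probability is at most $x^{7.6j}$.

We claim that $\binom nj\le x^{-7.1j}$ for $x\le0.98$. For $x\le1/2$ this follows from $\binom nj\le(e/x)^j$. For $1/2\le x\le0.98$, we have $\binom nj\le(50e)^{(1-x)n}$, while concavity gives $(1-x)\log2\le x\log(1/x)$. Since $\log(50e)/\log2<7.1$, the claim follows.

The failure probability is thus at most $\sum_{1\le j\le0.98n}(j/n)^{j/2}=o(1)$. The last statement is immediate from (SA.0). ∎

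**Lemma SA.2.2.** *For $1\le j\le n/50$, the expected number of light sets of size $j$ is at most*
$$\frac{2n}{c}\,j^{-2}\,9^{-j}.$$
*For light sets containing a cycle, the bound may be multiplied by $j^2p$. For $j\le L$ and large $n$, the bound also holds in the graph obtained by deleting a fixed set of bounded size.*

*Proof.* The expected number of $j$-vertex trees in $G$ is
$$\binom nj j^{j-2}p^{j-1}\le\frac nc\,j^{-2}(ec)^j.$$
If the vertex set of such a tree is light, at most $\tau j-(j-1)=cj/2+1$ edges leave it. The number $K$ of leaving edges is independent of the internal edges, and is binomial with mean at least $0.98cj$. Hence
$$\mathbf P(K\le cj/2+1)\le2^{cj/2+1}\,\mathbf E\,2^{-K}\le2^{cj/2+1}e^{-0.49cj}\le2e^{-0.143cj}.$$
For $c\ge50$ we have $ec\,e^{-0.143c}\le0.107<1/9$, which proves the first claim. A cycle requires one more internal edge, which gives the factor $j^2p$. In the last claim, the mean of $K$ is still at least $0.98cj$. ∎

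## SA.3 CLT for Cluster Statistics

Call a weight $w(U)=w(T,d)$ *admissible* if it does not depend on $n$ or on vertex labels, vanishes unless $U$ is a cluster, and satisfies $|w(U)|\le C|U|2^{|U|}$ for some constant $C$. Define
$$X(w)=\sum_{|U|\le L}w(U),\qquad \mu(w)=\sum_{j\ge1}\frac{c^{j-1}}{j!}\sum_T\mathbf E\big[w(T,(D_1,\dots,D_j))\big].$$
By Lemma SA.1.1, $w_t$ is admissible for $0\le t\le\tau$, and $\partial^\pm w_t$ is admissible for $0<t<\tau$.

We use the local law of large numbers for $G(n,c/n)$ (van der Hofstad, 2024, Chapter 2). It says that the average over vertices of a bounded function of the rooted ball of a fixed radius converges in probability to a constant. By truncation, convergence holds in $L^1$ for such functions bounded by a polynomial in the degree of the root.

**Proposition SA.3.1.** *Let $w$ be admissible.*

*(a) The series $\mu(w)$ converges absolutely, and $\mathbf EX(w)=n\mu(w)+O(1)$.*

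*(b) $\operatorname{Var}X(w)=O(n)$.*

*(c) The vector $n^{-1/2}\big(X(w)-\mathbf EX(w),\ e(G)-\mathbf Ee(G)\big)$ converges to a centered Gaussian vector, possibly degenerate, with convergence of covariances.*

*Proof.* (a) Fix a tree $T$ on $j\le L$ vertices and outside degrees $d$ that make it light, so that $\sum_ud_u\le\tau j$. For a fixed $j$-set $U$, the Poisson approximation to the binomial gives
$$\binom nj\,\mathbf P\big(U\text{ has data }(T,d)\big)=n\,\frac{c^{j-1}}{j!}\prod_u\frac{e^{-c}c^{d_u}}{d_u!}\,\big(1+O(j^2/n)\big).$$
Letting $n\to\infty$ with $j$ fixed and using Lemma SA.2.2, we obtain
$$\frac{c^{j-1}}{j!}\sum_T\mathbf P\big((T,D)\text{ is light}\big)\le\frac2c\,j^{-2}9^{-j}. \tag{SA.2}$$
This proves absolute convergence. The approximation errors and the sets with cycles contribute $O\big(\sum_j j(2/9)^j\big)=O(1)$ to the mean. The terms of $n\mu(w)$ with $j>L$ sum to $O(n(2/9)^L)=o(1)$.

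(b) Let $X_{>\ell}$ be the part of $X(w)$ with $|U|>\ell$. We prove the stronger bound
$$\operatorname{Var}X_{>\ell}\le C'n(8/9)^\ell\qquad(\ell\ge0). \tag{SA.3}$$
Let $m_j=\mathbf E|w(U)|$ for $|U|=j$, so that $\binom njm_j=O(n(2/9)^j)$. Write $U\sim V$ if the sets intersect or are joined by an edge.

If $U\sim V$ and both are clusters, then $U\cup V$ is light. For a given $j$-set $Q$, we have $\sum_{U\cup V=Q}2^{|U|+|V|}=8^j$. Lemma SA.2.2 therefore gives
$$\sum_{\ell<|U|,|V|\le L}\mathbf E\big[|w(U)w(V)|;\,U\sim V\big]=O\Big(n\sum_{j>\ell}(8/9)^j\Big). \tag{SA.4}$$

Now let $U,V$ be disjoint, of sizes $j,k\le L$, and let $A$ be the event that no edge joins them. Given $A$, the two weights are independent, so
$$\mathbf E[w(U)w(V);A]=\frac{\mathbf E[w(U);A]\,\mathbf E[w(V);A]}{\mathbf P(A)}.$$
Here $\mathbf P(A)=1-O(jk/n)$. A cluster $U$ has at most $\tau j$ leaving edges, and given its data, each has a uniformly distributed outer endpoint. Thus $|\mathbf E[w(U);A^c]|=O(jk/n)\,m_j$, and likewise for $V$. It follows that
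$$|\operatorname{Cov}(w(U),w(V))|\le\mathbf E\big[|w(U)w(V)|;\,U\sim V\big]+O(jk/n)\,m_jm_k.$$
For intersecting sets the same bound holds with $m_jm_k$ as the last term, and at most a fraction $jk/n$ of all pairs of these sizes intersect. The last terms therefore sum to $O\big(n(\sum_{j>\ell}j(2/9)^j)^2\big)$. Together with (SA.4), this proves (SA.3).

(c) By (SA.3), we may assume that $w$ vanishes on sets of size greater than some fixed $\ell$. By the Cramér–Wold device, it suffices to treat $Y=aX(w)+b\,e(G)$. Write $Y=\sum_{1\le|U|\le\ell}y(U)$, where $y(U)=aw(U)$, with $b\deg(u)/2$ added when $U=\{u\}$.

Let $Y_U$ be the same statistic computed in $G-U$, and put $\Delta_U=Y-Y_U$. Then $Y_U$ is independent of $y(U)$. Vertices in a cluster of size at most $\ell$ have degree at most $\tau\ell$, so in any graph each vertex lies in boundedly many such clusters. Deleting $U$ changes only the weights of sets that meet $U$ or its neighbors. Hence
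$$|\Delta_U|=O(|U|+i(U)),\qquad \sum_U\mathbf E\big[|y(U)-\mathbf Ey(U)|\,\Delta_U^2\big]=O(n).$$

Put $\bar Y=(Y-\mathbf EY)/\sqrt n$ and $\psi(\theta)=\mathbf Ee^{\mathrm i\theta\bar Y}$. Independence and Taylor's theorem give
$$\begin{aligned}\psi'(\theta)&=\frac{\mathrm i}{\sqrt n}\sum_U\mathbf E\Big[\big(y(U)-\mathbf Ey(U)\big)\,e^{\mathrm i\theta\bar Y}\big(1-e^{-\mathrm i\theta\Delta_U/\sqrt n}\big)\Big]\\&=-\theta\,\mathbf E\big[Re^{\mathrm i\theta\bar Y}\big]+O(\theta^2n^{-1/2}),\end{aligned}$$
where $R=n^{-1}\sum_U(y(U)-\mathbf Ey(U))\Delta_U$. Independence also gives $\mathbf ER=\operatorname{Var}\bar Y$.

We check that $R$ converges in $L^1$ to a constant $v$. Sharing each term equally among the vertices of $U$ expresses $n^{-1}\sum_Uy(U)\Delta_U$ as a vertex average to which the local law of large numbers applies.

The remaining part of $R$ is a linear combination, with convergent coefficients, of the averages of $\Delta_U$ over all $j$-sets, $j\le\ell$. If the points of $U$ are at pairwise distance greater than $2\ell+2$, then $\Delta_U=\sum_{u\in U}\Delta_{\{u\}}$. A uniformly chosen $j$-set has this property whp, and the variables involved have bounded second moments. So each average differs by $o(1)$ in $L^1$ from $jn^{-1}\sum_u\Delta_{\{u\}}$, and the local law of large numbers applies again.

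Thus $\psi'(\theta)=-v\theta\psi(\theta)+o(1)$ uniformly on compact sets. Since $\psi(0)=1$, we get $\psi(\theta)\to e^{-v\theta^2/2}$, and also $\operatorname{Var}\bar Y\to v$. ∎

By Chebyshev's inequality, $|X(w)/n-\mu(w)|>\varepsilon$ has probability $O(1/n)$. The event $e(G)=\lfloor cn/2\rfloor$ has probability of order $n^{-1/2}$. Therefore
$$X(w)/n\stackrel p\longrightarrow\mu(w)\quad\text{in both models.} \tag{SA.5}$$

## SA.4 The Limiting Equation

Let $W$ be the union of all clusters of size at most $L$. Let $\mathcal E$ be the event that $|W|\le n/50$ and that no light set has size in $(L,n/50]$.

**Lemma SA.4.1.** *The event $\mathcal E$ holds whp in both models. On $\mathcal E$, for all $0\le t\le\tau$,*
$$H(t)=e(G)-tn+X(w_t). \tag{SA.6}$$
*Moreover, every smallest maximizer $B$ in (SA.0) is a union of connected $t$-essential sets of size at most $L$.*

*Proof.* By Lemma SA.2.2, a light set with size in $(L,n/50]$ exists with probability $O(n9^{-L})=O(1/n)$. The weight $w^\circ(U)=|U|\,\mathbf 1\{U\text{ is a cluster}\}$ is admissible, and $|W|\le X(w^\circ)$. By (SA.2),
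$$\mu(w^\circ)\le\frac1{4c}<\frac1{50}. \tag{SA.7}$$
So $\mathbf P(\mathcal E^c)=O(1/n)$, which suffices for both models.

Assume $\mathcal E$. A smallest maximizer $B$ is empty or $t$-essential. By additivity, each of its components is $t$-essential. These components are therefore clusters of size at most $n/50$, and hence of size at most $L$. So $B\subseteq W$.

Every subset of $W$ is feasible, so the maximum of $g_t$ in (SA.0) is $f_t(W)$. By Möbius inversion, $f_t(W)=\sum_{U\subseteq W}w_t(U)$. Only clusters contribute, and the clusters inside $W$ are exactly those of size at most $L$. ∎

Combining (SA.5) and (SA.6), we have in both models
$$\frac{H(t)}n\stackrel p\longrightarrow\varphi(t,c),\qquad\frac{\partial^\pm H(t)}n\stackrel p\longrightarrow\partial^\pm\varphi(t,c), \tag{SA.8}$$
the first for $0\le t\le\tau$ and the second for $0<t<\tau$. Here (2.2) may be differentiated term by term from either side, by Lemma SA.1.1(c) and (SA.2).

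**Lemma SA.4.2.** *If $t\in[1,\tau)$ is rational, then $\partial^+\varphi(t,c)>\partial^-\varphi(t,c)$.*

**Proof Sketch.** The jump $\partial^+H(t)-\partial^-H(t)$ is the difference in size between a largest and a smallest maximizer in (SA.0). We find linearly many paths that avoid a smallest maximizer and can be added to it at no cost.

*Proof.* **Step 1.** Let $q$ be the denominator of $t$ in lowest terms. Let $P_j$ be the fractional part of $jt$ for $0\le j<q$, and put $P_q=1$. The numbers
$$k_j=t+1-P_j+P_{j-1},\qquad 1\le j\le q,$$
are positive integers, and they are at least 2 if $q\ge2$. A *neutral path* is an induced path $v_1,\dots,v_q$ in which $v_j$ has degree $k_j$ in $G$. For a subpath,
$$g_t(\{v_a,\dots,v_b\})=\sum_{j=a}^b(t-k_j)+(b-a)=P_b-P_{a-1}-1\le0,$$
with equality for the whole path. By additivity, a neutral path $U$ satisfies
$$g_t(U)=0,\qquad g_t(B)\le0\quad\text{for all }B\subseteq U. \tag{SA.9}$$
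Since $t<\tau$, it follows that $U$ is a cluster, so $U\subseteq W$ for large $n$. By (SA.1), $g_t(B\cup U)\ge g_t(B)$ for every $B$. On $\mathcal E$, adding all neutral paths to a smallest maximizer therefore gives another maximizer.

**Step 2.** Call a neutral path $U$ *clean* if none of its outside neighbors belongs to a set of size at most $L$ that is light in $G-U$. We show that a clean path meets no connected $t$-essential set $Q$ with $|Q|\le L$.

Suppose it does. Since $g_t(Q)>0$, (SA.9) shows that $Q\not\subseteq U$. So $Q\setminus U$ has a component $Q'$ containing a neighbor of $U$. No edge of $G-U$ that touches $Q'$ also touches $Q\setminus Q'$. Hence
$$0<g_t(Q)-g_t(Q\setminus Q')\le t|Q'|-i_{G-U}(Q').$$
Thus $Q'$ is light in $G-U$, a contradiction.

By Lemma SA.4.1, on $\mathcal E$ clean paths avoid every smallest maximizer. Let $N$ be the number of clean paths. Each vertex lies in boundedly many neutral paths, so $N=O(n)$ deterministically, and for some $\delta>0$,
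$$\partial^+H(t)-\partial^-H(t)\ge\delta N\quad\text{on }\mathcal E. \tag{SA.10}$$

**Step 3.** The expected number of neutral paths is asymptotic to a positive multiple of $n$. Condition on a given sequence of vertices forming one, with vertex set $U$. The outside neighborhoods of its vertices are then independent uniform subsets of bounded size, independent of $G-U$.

By Lemma SA.2.2 and Markov's inequality, with probability at least $1/2$ the light sets of $G-U$ of size at most $L$ cover fewer than $n/2$ vertices. So $U$ is clean with probability bounded away from zero, and $\liminf\mathbf EN/n>0$. The lemma follows from (SA.8) and (SA.10). ∎

*Proof of Proposition 2.1.* Absolute convergence is Proposition SA.3.1(a). Convexity and the bounds on the slopes pass from $H/n$ to $\varphi$ by (SA.8).

Taking $B=\varnothing$ in (SA.0) gives $\varphi(c/2,c)\ge0$. Since $f_\tau(W)\le\tau|W|$, (SA.7) gives $\varphi(\tau,c)\le-1+\tau/(4c)<0$. So there is a unique zero, and it lies in $[c/2,\tau)$. By Lemma SA.2.1 and (SA.8), $\rho(G_n)$ converges in probability to this zero, which is therefore $\varrho(c)$.

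At irrational $t$, every term of (2.2) is differentiable by Lemma SA.1.1(c), so the two one-sided derivatives of $\varphi$ agree. At rational $t\ge1$, they differ by Lemma SA.4.2. ∎

## SA.5 Proofs of the Theorems

Write $\varrho=\varrho(c)$ and $\rho=\rho(G_n)$.

**Lemma SA.5.1.** *In each model, $H(\varrho)/\sqrt n\stackrel d\longrightarrow\sigma Z$ for some $\sigma>0$.*

*Proof.* Let $\hat H=e(G)-\varrho n+X(w_\varrho)$, which equals $H(\varrho)$ whp. Since $\varphi(\varrho,c)=0$, Proposition SA.3.1 gives $\mathbf E\hat H=O(1)$ and
$$n^{-1/2}\big(\hat H,\ e(G)-cn/2\big)\stackrel d\longrightarrow(Z_1,Z_2),$$
where the limit is centered Gaussian and the covariances converge.

**Step 1.** We show that the limit is nondegenerate. Suppose $aZ_1+bZ_2=0$ almost surely, so that $\operatorname{Var}(a\hat H+b\,e(G))=o(n)$.

Condition on all components with at least three vertices. This determines $\hat H$, because a component $Q$ with one or two vertices contributes $e(Q)-\varrho|Q|+f_\varrho(Q)=0$. Let $M$ be the number of remaining vertices, and let $K$ be the number of edges among them. Whp $M\ge e^{-c}n/2$. Conditionally,
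$$\frac{\mathbf P(K=k+1)}{\mathbf P(K=k)}=\frac{p\,(M-2k)(M-2k-1)}{2(1-p)(k+1)}.$$
At a mode $k_0$, both $k_0$ and $M-2k_0$ are of order $n$. So this ratio is $1+O(n^{-1/2})$ for $|k-k_0|\le\sqrt n$. All point probabilities of $K$ are then $O(n^{-1/2})$, and its conditional variance is at least a positive multiple of $n$. This forces $b=0$.

It remains to exclude $Z_1=0$. In that case $H(\varrho)=o_p(\sqrt n)$, and by contiguity the same holds with edge probability $(c+n^{-1/2})/n$. The latter graph is obtained by adding about $\sqrt n/2$ random edges. A fraction at least $0.98^2-o_p(1)$ of them falls inside a maximizing set $S$ of the original graph. So $H(\varrho)$ rises by at least $0.4\sqrt n$ whp, a contradiction. This proves the lemma in the binomial model.

**Step 2.** Let $m=\lfloor cn/2\rfloor$ and $A=\{H(\varrho)\le x\sqrt n\}$. Since $H(\varrho)$ is nondecreasing in the edge set, $\mathbf P(A\mid e(G)=k)$ is nonincreasing in $k$. For $\varepsilon>0$, it follows that
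$$\mathbf P\big(A\mid 0\le e(G)-m\le\varepsilon\sqrt n\big)\le\mathbf P\big(A\mid e(G)=m\big)\le\mathbf P\big(A\mid 0\le m-e(G)\le\varepsilon\sqrt n\big).$$
Let $n\to\infty$ and then $\varepsilon\to0$. Both bounds tend to $\mathbf P(Z_1\le x\mid Z_2=0)$. By Step 1, this is a centered normal distribution function with positive variance. This proves the lemma in the uniform model. ∎

*Proof of Theorem 3.1.* Work on the event of Lemma SA.2.1. Then $H(\rho)=0$, and $-|S_n|$ is a subgradient of $H$ at $\rho$. Fix a small $\varepsilon>0$. Whp $|\rho-\varrho|<\varepsilon$, and by Lemma SA.5.1, whp $H(\varrho)\ne0$.

If $H(\varrho)>0$, then $\varrho<\rho<\varrho+\varepsilon$. By convexity, both
$$-\frac{H(\varrho)}{\rho-\varrho}\qquad\text{and}\qquad-|S_n|$$
lie between $\partial^+H(\varrho)$ and $\partial^+H(\varrho+\varepsilon)$. If $H(\varrho)<0$, they lie instead between $\partial^-H(\varrho-\varepsilon)$ and $\partial^-H(\varrho)$.

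Apply (SA.8) and let $\varepsilon\to0$. The right derivative of a convex function is right-continuous, and its left derivative is left-continuous. Therefore
$$\frac{H(\varrho)}{n(\rho-\varrho)}=s\big(H(\varrho)\big)+o_p(1),\qquad\frac{|S_n|}n=s\big(H(\varrho)\big)+o_p(1).$$
The function $s$ depends only on the sign of its argument and is continuous away from zero. Lemma SA.5.1 and the continuous mapping theorem give the joint limit. Parts (a) and (b) follow from Proposition 2.1. ∎

*Proof of Theorem 3.2.* The coefficient of $w_t(T,d)$ in (2.2) is a constant multiple of $c^{k}e^{-cj}$, where $k=j-1+\sum_ud_u$. Differentiating in $c$ multiplies it by $k/c-j$, which has absolute value at most $j$ for light data. By (SA.2), the series and its derivative in $c$ converge locally uniformly on $\{c\ge50,\ 0\le t\le c/2+1\}$. So $\varphi$ and $\partial_c\varphi$ are jointly continuous.

Raising $c$ by $h$ adds at least $(0.98^2h/2-o_p(1))n$ edges inside a maximizing set of (SA.0). Hence $\partial_c\varphi\ge0.48$. Since $\varphi$ is strictly decreasing in $t$, its zero $\varrho(c)$ is continuous and strictly increasing. As $h\to0$,
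$$0=\varphi(\varrho(c+h),c+h)=\varphi(\varrho(c+h),c)+h(\gamma+o(1)).$$
The first term on the right equals $-(\varrho(c+h)-\varrho(c))(s(h)+o(1))$. This gives both one-sided derivatives.

The equivalences follow from Proposition 2.1 and Theorem 3.1. The preimage of the rationals under a continuous, strictly increasing function is countable and dense. ∎

*Proof of Theorem 3.3.* For $t<\rho$, convexity in $t$ shows that every maximizer in (3.1) is at least as large as a densest subgraph. For $t\ge\rho$, the maximum is zero. On the event of Lemma SA.2.1, the right side of (3.1) therefore equals $\max(H(t),0)$. By (SA.8), the limiting load distribution $\mathcal L$ satisfies
$$\int(x-t)_+\,\mathcal L(dx)=\max\big(\varphi(t,c),0\big),\qquad0\le t\le\tau.$$
So $\mathcal L$ is supported on $[0,\varrho]$ and has mass $\overline s$ at $\varrho$. On $(0,\varrho)$ it is the distributional second derivative of $\varphi(\cdot,c)$.

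By Lemma SA.1.1(c) and (SA.2), that derivative is a sum of signed measures carried by the rationals, and the sum converges in total variation. Hence it too is carried by the rationals. Lemma SA.4.2 shows that every rational in $[1,\varrho)$ has positive mass. ∎
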